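# The tower height in the regularity lemmas of Szemerédi and Green

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the order of the tower height in Szemerédi's regularity lemma in its original form. In the worst case, an ε-regular partition needs a number of parts that is a tower of twos of height $\Theta(\varepsilon^{-9/2}/\log(1/\varepsilon))$. This improves both the upper bound $O(\varepsilon^{-5})$ from Szemerédi's proof and the lower bound $\Omega(\varepsilon^{-2})$ of Fox and Lovász, and answers a question of Gowers. More generally, we find the joint dependence on the density error, the subset size and the proportion of irregular pairs. We also show that the tower height in Green's arithmetic regularity lemma in $\mathbb F_2^n$ is $\Theta(\varepsilon^{-3})$.

## 1. Introduction

Let $\operatorname{twr}(0)=1$ and $\operatorname{twr}(h+1)=2^{\operatorname{twr}(h)}$. Let $\log^*M$ be the least $h$ with $\operatorname{twr}(h)\ge M$. Logarithms are to base 2, and implied constants are absolute. Throughout, $\varepsilon,\delta,\eta$ are positive and smaller than a suitable absolute constant.

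A pair $(X,Y)$ of vertex sets in a graph is *$(\varepsilon,\delta)$-regular* if $|d(X',Y')-d(X,Y)|\le\varepsilon$ for all $X'\subseteq X$, $Y'\subseteq Y$ with $|X'|\ge\delta|X|$ and $|Y'|\ge\delta|Y|$. Here $d$ is the edge density. An equitable partition into $k$ parts is *$(\varepsilon,\delta,\eta)$-regular* if all but at most $\eta k^2$ ordered pairs of parts are $(\varepsilon,\delta)$-regular. Let $M(\varepsilon,\delta,\eta)$ be the least $M$ such that every graph has such a partition with at most $M$ parts. Put $M(\varepsilon)=M(\varepsilon,\varepsilon,\varepsilon)$.

Szemerédi's proof [11] gives $\log^*M(\varepsilon,\delta,\eta)=O(\varepsilon^{-2}\delta^{-2}\eta^{-1})$, so $\log^*M(\varepsilon)=O(\varepsilon^{-5})$. Gowers [5] proved $\log^*M(\varepsilon)=\Omega(\varepsilon^{-1/16})$ and asked for the correct order of the tower height. Moshkovitz and Shapira [10] gave a short proof of a bound of this type. Conlon and Fox [1] showed that the height is $\Theta(\eta^{-1})$ for fixed small $\varepsilon,\delta$. Fox and Lovász [2] proved that the height is $\Theta(\varepsilon^{-2})$ for a different version of the lemma, in which cut discrepancies are summed over all pairs of parts. Their theorem gives the best previous lower bound for the original version, $\log^*M(\varepsilon)=\Omega(\varepsilon^{-2})$.

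We show that neither $\varepsilon^{-2}$ nor $\varepsilon^{-5}$ is the correct order.

**Theorem 1.** *We have $\log^*M(\varepsilon,\delta,\eta)=\Theta(\Lambda)$, where*
$$\Lambda=\frac1{\varepsilon^2\delta\eta}\,\min\left\{\frac1\eta,\ \frac1{\sqrt\delta\,\log(1/\delta)}\right\}.$$
*In particular,*
$$\log^*M(\varepsilon)=\Theta\!\left(\frac{\varepsilon^{-9/2}}{\log(1/\varepsilon)}\right).$$

Thus, when the other two parameters are fixed, the height has order $\varepsilon^{-2}$, $\delta^{-1}$ and $\eta^{-1}$ respectively.

For $f:\mathbb F_2^n\to[0,1]$ and a subspace $H$, call a coset $C$ of $H$ *$\varepsilon$-regular* if $|\mathbb E_{x\in C}f(x)\chi(x)|\le\varepsilon$ for every character $\chi$ that is nontrivial on $H$. Call $H$ *$(\varepsilon,\eta)$-regular* if all but at most an $\eta$-fraction of its cosets are $\varepsilon$-regular. Let $A(\varepsilon,\eta)$ be the least number such that every such $f$ has an $(\varepsilon,\eta)$-regular subspace of index at most $A(\varepsilon,\eta)$.

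Green [6] proved that $\log^*A(\varepsilon,\varepsilon)$ is $O(\varepsilon^{-3})$ and $\Omega(\log(1/\varepsilon))$. Hosseini, Lovett, Moshkovitz and Shapira [7] improved the lower bound to $\Omega(\varepsilon^{-1})$. In contrast to the graph case, the standard energy-increment bound is sharp here.

**Theorem 2.** *We have $\log^*A(\varepsilon,\eta)=\Theta(\varepsilon^{-2}\eta^{-1})$. In particular, $\log^*A(\varepsilon,\varepsilon)=\Theta(\varepsilon^{-3})$.*

### Method

For the upper bound in Theorem 1, we build a sequence of refining partitions and use parts from $L$ consecutive levels simultaneously. Suppose the energy grows by $e$ per level.

For parts from different levels, regularity reduces to a condition on degrees, which fails with probability $O(Le/\varepsilon^2\delta)$. (Degree-regular partitions were studied by Garbe and Hladký [4].) Two parts come from the same level with probability only $1/L$. By merging a random number of atoms into each part, we make the contribution of these pairs $O(e/(L\varepsilon^2\delta^2\log^2(1/\delta)))$. Optimizing $L$ gives $\Lambda$.

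The lower bounds use nested partitions as in [5], sparse activation as in [1], and signed increments as in [2]. Unlike those papers, we do not show that a regular partition nearly refines the successive levels. We first handle parts chosen independently of the random construction. A transfer lemma then shows that knowing the construction does not help in choosing the parts.

Section 2 proves Theorem 2 and is independent of the rest. Sections 3–5 prove Theorem 1.

## 2. Green's regularity lemma

The upper bound is Green's argument. If $H$ has index $k$ and is not regular, intersect it with the kernel of one witnessing character for each irregular coset. The new index is at most $k2^k$. The mean square of the coset averages of $f$ increases by at least $\varepsilon^2\eta$, so there are at most $\varepsilon^{-2}\eta^{-1}$ steps.

For the lower bound we modify the construction of [7], giving each level its own sign bit.

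**Construction.** Let $\theta=3\varepsilon$, and let $p\in[64\eta,128\eta)$ be a power of two. Take $s=\lfloor c\varepsilon^{-2}\eta^{-1}\rfloor$, with the constant $c>0$ small enough that $64\theta^2(2+sp)\le1/4$. Put $p_t=\max(p,2^{-t})$ and $d_0=20$.

For $1\le t\le s$, choose $B_t\subseteq\mathbb F_2^{d_{t-1}}$ of density $p_t$, and put $d_t=|B_t|/16$. By induction, $d_{t-1}\ge2t+8$ and $d_t\ge2^{d_{t-1}/2}$. Hence $d_t/4\ge2^{d_{t-1}/4}$, and $d_s\ge\operatorname{twr}(s)$.

Choose $\xi_t:B_t\to\mathbb F_2^{d_t}$ so that, for each nonzero $(z,x)\in\mathbb F_2\times\mathbb F_2^{d_t}$,
$$z+\langle x,\xi_t(b)\rangle=1\quad\text{for at least a quarter of all }b\in B_t.\tag{1}$$
By Hoeffding's inequality, a random map fails with probability at most $2^{d_t+1}e^{-|B_t|/8}<1$.

Our space has coordinates $x_t\in\mathbb F_2^{d_t}$ for $0\le t\le s$ and $z_t\in\mathbb F_2$ for $1\le t\le s$. Set
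$$\chi_t=\begin{cases}(-1)^{z_t+\langle x_t,\xi_t(x_{t-1})\rangle}&\text{if }x_{t-1}\in B_t,\\0&\text{otherwise.}\end{cases}$$
Let $f=1$ where $x_0=0$. Elsewhere let $f$ be $\frac14+\theta\sum_t\chi_t$, truncated to $[0,\frac12]$. To prove Theorem 2, it suffices to show that no subspace $H\ne\{0\}$ is $(\varepsilon,\eta)$-regular.

**Case 1: $H$ has a nonzero projection $H_0$ to the block $x_0$.** At least a $2^{-20}$-fraction of the cosets meet $\{x_0=0\}$. On such a coset, $f$ has average $1$ on the fibre $x_0=0$ and at most $1/2$ on the other fibres. Fourier inversion on $H_0$ gives a nontrivial coefficient of size at least $2^{-22}$. So $H$ is not regular.

**Case 2: $x_0$ vanishes on $H$.** Let $i$ be least such that some $h\in H$ has nonzero $(z_i,x_i)$-component. Let $\mathcal E$ be the set of points for which $x_0\ne0$ and $b=x_{i-1}\in B_i$ satisfies the equation in (1) for this component. Then $\mathcal E$ has density at least $p_i/8$. It depends only on $x_0$ and $x_{i-1}$, so it is a union of $H$-cosets.

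Put $\Sigma'=\sum_{t\ne i}\chi_t$. The bits $z_t$ are independent and uniform on $\mathcal E$, so
$$\mathbb E[\Sigma'^2\mid\mathcal E]\le1+\sum_{t\ge2}p_t\le2+sp.$$
Thus $\theta|\Sigma'|\le1/8$ on at least three quarters of $\mathcal E$. At least half of the cosets $C\subseteq\mathcal E$ therefore satisfy this inequality at half or more of their points.

Fix such a coset $C$, and let $e$ be the unit vector of the coordinate $z_i$. Adding $e$ negates $\chi_i$ and preserves $\Sigma'$. So $(f(x)-f(x+e))\chi_i(x)$ is nonnegative on $C$, and equals $2\theta$ wherever $\theta|\Sigma'|\le1/8$. Hence
$$\mathbb E_C[f\chi_i]+\mathbb E_{C+e}[f\chi_i]\ge\theta>2\varepsilon.$$
On both cosets, $\chi_i$ agrees with a character taking the value $-1$ at $h$. So $C$ or $C+e$ is irregular. The proportion of irregular cosets is at least $p_i/32>\eta$. ∎

## 3. Fractional partitions

A *kernel* is a $[0,1]$-valued function $W$ of two variables. For probability measures $\mu,\nu$, write $W(\mu,\nu)=\iint W\,d\mu\,d\nu$. Define
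$$\operatorname{osc}_\delta(\mu,\nu)=\sup W(\mu',\nu')-\inf W(\mu',\nu'),$$
where $\mu',\nu'$ range over probability measures with $\mu'\le\mu/\delta$ and $\nu'\le\nu/\delta$. Call $(\mu,\nu)$ *$(\varepsilon,\delta)$-uniform* if $\operatorname{osc}_\delta(\mu,\nu)\le\varepsilon$. For uniform measures on vertex sets, this implies $(\varepsilon,\delta)$-regularity.

A *system* of size $M$ on a probability space $(\Omega,\lambda)$ is a random probability measure $\mu$ that takes at most $M$ values and satisfies $\mathbb E\mu=\lambda$. Write $w(\mu)$ for the probability of the value $\mu$, so that $\mu\le\lambda/w(\mu)$. The system is *$(\varepsilon,\delta,\eta)$-uniform* if two independent copies form an $(\varepsilon,\delta)$-uniform pair with probability at least $1-\eta$.

The *cut norm* $\|E\|_\square$ with respect to $\mu\times\nu$ is the supremum of $|\iint E(u,v)f(u)g(v)\,d\mu\,d\nu|$ over $[0,1]$-valued $f,g$. We use two standard facts.

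* **Weak regularity** [3, 9]. For every kernel $W$ and $0<\kappa<1$, there is a kernel $S$ with $\|W-S\|_\square\le\kappa$ that is constant on products of cells, for some partitions of the two sides into $2^{O(\kappa^{-2})}$ cells.
* If $|E|\le1$ and $t(E)=\mathbb E[E(u,v)E(u,v')E(u',v)E(u',v')]$, then $\|E\|_\square^4\le t(E)\le4\|E\|_\square$. The first inequality is Cauchy–Schwarz twice. The second follows by fixing $u',v'$.

**Lemma 3 (comparison).** *Let $\gamma=\varepsilon\delta^2/8$, and let $S$ be a kernel that is constant on products of cells. Suppose that the vectors of cell masses of $\mu$ and $\tilde\mu$ are within $\gamma$ in $\ell^1$, and likewise for $\nu$ and $\tilde\nu$. Suppose also that $\|W-S\|_\square\le\gamma$ with respect to both $\mu\times\nu$ and $\tilde\mu\times\tilde\nu$. Then $\operatorname{osc}_{2\delta}(\tilde\mu,\tilde\nu)\le\operatorname{osc}_\delta(\mu,\nu)+\varepsilon$.*

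*Proof.* Replacing $W$ by $S$ changes each density in question by at most $\gamma/\delta^2$. Consider a probability measure $f\tilde\mu$ with $f\le1/(2\delta)$. When evaluating $S$, we may assume that $f$ is constant on cells. Then $|\mu(f)-1|\le\gamma/(2\delta)\le1/2$. So $f\mu/\mu(f)\le\mu/\delta$, and its cell masses are within $\gamma/\delta$ in $\ell^1$ of those of $f\tilde\mu$.

Do the same on the other side. Each density for $(\tilde\mu,\tilde\nu)$ is then within $2\gamma/\delta^2+2\gamma/\delta\le\varepsilon/2$ of one for $(\mu,\nu)$. ∎

For a tuple $U$ of points, let $\mu_U$ denote its empirical measure.

**Lemma 4 (sampling).** *Let $r=\lceil\exp((\varepsilon\delta\eta)^{-C})\rceil$, with $C$ a large constant. If $(\mu,\nu)$ is $(\varepsilon,\delta)$-uniform, and $U\sim\mu^r$ and $V\sim\nu^r$ are independent, then $(\mu_U,\mu_V)$ is $(2\varepsilon,2\delta)$-uniform with probability at least $1-\eta$.*

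*Proof.* Let $\gamma$ be as in Lemma 3. Apply weak regularity with $\kappa=\eta\gamma^4/20$, obtaining $S$ with at most $m$ cells per side. For the empirical measures, $\mathbb E\,t(W-S)\le4\kappa+2/r$. The expected $\ell^1$ error in the cell masses is at most $\sqrt{m/r}$ on each side. Apply Markov's inequality and Lemma 3. ∎

**Lemma 5 (rounding).** *Suppose a graph, with the uniform measure on its vertices, has an $(\varepsilon,\delta,\eta)$-uniform system of size $M$. Then it has a $(2\varepsilon,2\delta,3\eta)$-regular equitable partition with at most $\exp((M/\varepsilon\delta\eta)^{O(1)})$ parts.*

*Proof.* Let $k=\lceil M/\eta\rceil$, and let $\gamma$ be as in Lemma 3. Apply weak regularity with error $\gamma/(4k^2)$, and let the common refinement of the two partitions have $m$ cells. If the number $n$ of vertices is at most $10km/\gamma$, use singletons.

Otherwise, for each $\mu$ create $\lfloor kw(\mu)\rfloor$ parts, each containing $\lfloor\mu(R)\lfloor n/k\rfloor\rfloor$ vertices from each cell $R$. These parts can be chosen disjoint because $\mathbb E\mu=\lambda$. Add at most $M$ empty parts to obtain $k$ parts, and distribute the remaining vertices to make the partition equitable.

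Each part assigned to $\mu$ has cell masses within $\gamma$ of those of $\mu$. Both $\mu$ and the uniform measure on that part are at most $2k\lambda$. Thus Lemma 3 applies to every pair of assigned parts. At most $2\eta k^2$ pairs involve an unassigned part. ∎

## 4. The upper bound in Theorem 1

Changing $\varepsilon,\delta,\eta$ by constant factors changes $\Lambda$ by a constant factor. By Lemma 5, it therefore suffices to find a $(12\varepsilon,\delta,O(\eta))$-uniform system of size $\operatorname{twr}(O(\Lambda))$.

Replace each vertex by an interval. Then $(\Omega,\lambda)$ is atomless, and $W$ is symmetric and $\{0,1\}$-valued. A uniform system on this space projects to one on the graph.

We call the parts of a finite partition its *atoms*. A random atom is always chosen with probability equal to its measure. Let $\lambda_x$ be $\lambda$ conditioned on $x$. Norms, inner products and covariances on $x$ refer to $\lambda_x$. Let $W_{xy}:L^2(y)\to L^2(x)$ be the integral operator with kernel $W$.

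### 4.1 One level

For partitions $F,F'$ of $x$, put
$$\operatorname{dep}(F,F')=\sum_{A\in F,\,B\in F'}|\lambda_x(A\cap B)-\lambda_x(A)\lambda_x(B)|\le2.$$
Also put
$$\Delta(x)=\sup_{h:x\to[0,1]}\ \mathbb E_{v\sim\lambda}\,|\operatorname{Cov}_x(h,W(\cdot,v))|.$$
The next lemma uses partitions by neighbourhoods of random vertices, a device used for example in [8].

**Lemma 6.** *Let $P'$ be a finite partition, $r\ge1$ an integer, and $0<\kappa<1/2$. There is a refinement $P$ of $P'$ with $|P|\le|P'|\exp((2^r/\kappa)^{O(1)})$, and for all $x,y\in P$ a partition $F_{xy}$ of $x$ into at most $2^r$ cells, with the following properties.*

*Let $\Pi_{xy}$ be conditional expectation on $F_{xy}$, and let $\rho_{xy}=\|(I-\Pi_{xy})W_{xy}\|_{\rm op}$. For independent random atoms $x,y,y'$,*
$$\text{(a) }\ \mathbb E\rho_{xy}^2\le3r^{-1/2},\qquad\text{(b) }\ \mathbb E\operatorname{dep}(F_{xy},F_{xy'})\le\kappa,\qquad\text{(c) }\ \mathbb E\Delta(x)\le\kappa.$$

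*Proof.* For $\mathbf v\in\Omega^r$ and $\sigma\in\{0,1\}^r$, let $C(\mathbf v,\sigma)=\{u:W(u,v_i)=\sigma_i\text{ for all }i\}$. For partitions $P,Q$, define
$$\begin{aligned}\Phi(P,Q)&=\mathbb E_{x\in P,\,y\in Q}\ \mathbb E_{\mathbf v\in y^r}\sum_\sigma\lambda_x(C(\mathbf v,\sigma))^2\\&=\mathbb E_{x\in P,\,y\in Q}\ \mathbb E_{u,u'\in x}\ \lambda_y\{v:W(u,v)=W(u',v)\}^r.\end{aligned}$$
By convexity, the first expression is nondecreasing under refinement of $P$, and the second under refinement of $Q$. Also $0\le\Phi\le1$.

Let $\tau=(\kappa/(9\cdot4^r))^2$. First refine $P'$ so that every atom has measure at most $\tau$. Then, as long as splitting each atom into at most two pieces can increase $\Phi(P,P)$ by more than $\tau$, do so. This stops within $1/\tau$ steps, giving the size bound.

For any sets $S_x\subseteq x$, let $P^+$ be the resulting split of the final partition $P$. By Cauchy–Schwarz,
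$$\mathbb E_{x,y}\,\mathbb E_{\mathbf v\in y^r}\sum_\sigma\operatorname{Cov}_x(1_{S_x},1_{C(\mathbf v,\sigma)})^2\le\Phi(P^+,P)-\Phi(P,P)\le\tau.\tag{2}$$
By convexity, the supremum defining $\Delta$ may be restricted to indicators. The point $v_1$ has law $\lambda$, and $W(\cdot,v_1)$ is a sum of at most $2^r$ of the indicators in (2). Hence $\mathbb E\Delta\le2^{r/2}\sqrt\tau$, proving (c).

Choose $\mathbf v_y\in y^r$ at random, independently for each $y$. Let $F_{xy}$ consist of the sets $x\cap C(\mathbf v_y,\sigma)$. Apply (2) to $S_x=x\cap C(\mathbf v',\sigma')$, sum over $\sigma'$, and average over an independent pair $(y',\mathbf v')$. Since $\mathbb P(y=y')\le\tau$, Cauchy–Schwarz shows that the left side of (b) has expectation at most $4^r\sqrt\tau+2\tau\le\kappa/3$.

Finally, write $w_v=W(\cdot,v)\in L^2(x)$. Then $W_{xy}W_{xy}^*=\mathbb E_{v\in y}\,w_v\otimes w_v$. Let $T$ be the empirical average of $w_v\otimes w_v$ over the entries of $\mathbf v_y$. We have $(I-\Pi_{xy})T=0$, so
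$$\rho_{xy}^2\le\|W_{xy}W_{xy}^*-T\|_{\rm HS}.$$
The right side has second moment at most $1/r$. By Markov's inequality, some choice of the samples satisfies both (a) and (b). ∎

### 4.2 The systems

Let $r=\lceil(\varepsilon\delta\eta)^{-9}\rceil$ and $H=\delta^{-1/12}$. Let $\mathcal K$ be the set of powers of two in $[1,H]$, so $|\mathcal K|\ge\frac1{12}\log(1/\delta)$.

Starting from $P_0=P_0'=\{\Omega\}$, we construct partitions $P_j,P_j'$ and systems $\mathcal S_j$ for $j\ge1$. Let $m_j$ be the total size of $\mathcal S_1,\dots,\mathcal S_{j-1}$, and put
$$T_j=|P_{j-1}|(4/\varepsilon)^{m_j},\qquad\kappa_j=(\varepsilon\delta\eta/T_j)^{10}.$$
Apply Lemma 6 to $P'_{j-1},r,\kappa_j$ to obtain $P_j$. Let $P_j'$ be its refinement by all the partitions $F_{xy}$.

The *type* of $y\in P_j$ records the atom of $P_{j-1}$ containing $y$. For each measure $\mu$ of an earlier system, it also records

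* the integer $\lfloor W(\mu,\lambda_y)/\varepsilon\rfloor$, and
* whether $\operatorname{Var}_{u\sim\mu}W(u,\lambda_y)\le\varepsilon^2\delta$.

There are at most $T_j$ types.

To sample from $\mathcal S_j$, choose $K\in\mathcal K$ uniformly, and choose a type with probability equal to the total measure of its atoms. Choose independent random atoms $x_1,\dots,x_K$ conditioned to have that type, and output
$$\mu=\frac1K\sum_{a=1}^K\lambda_{x_a}.$$
Given $K$, each $x_a$ is distributed as a random atom of $P_j$. So $\mathcal S_j$ is a system.

We have $|P_j'|\le|P_j|2^{r|P_j|}$, and $\mathcal S_j$ has size at most $H|P_j|^H$. Thus each step increases $\max(|P_j|,m_{j+1},2^r)$ by a bounded number of exponentiations. Hence
$$\log^*m_{j+1}=O(j+\log^*r).\tag{3}$$

Let $W_j$ be the conditional expectation of $W$ on $P_j\times P_j$. The energies $E_j=\|W_j\|_2^2$ are nondecreasing and lie in $[0,1]$.

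### 4.3 Pairs from different levels

**Lemma 7.** *Let $1\le i<j$, and let $\mu\sim\mathcal S_i$ and $\nu\sim\mathcal S_j$ be independent. Then*
$$\mathbb P(\operatorname{osc}_\delta(\mu,\nu)>5\varepsilon)\le\frac{E_{j+1}-E_{i-1}}{\varepsilon^2\delta}+O(\eta).$$

*Proof.* Define $W^\circ(u,v)=W(u,\lambda_y)$ for $v\in y\in P_j$. On $x\times y$, this is the function $W_{xy}1$, which is within $\rho_{xy}$ of $\Pi_{xy}W_{xy}1$ in $L^2$. Since $P_{j+1}$ refines every $F_{xy}$, Pythagoras gives $\|W^\circ\|_2^2\le E_{j+1}+3r^{-1/2}$.

Write $\nu=K^{-1}\sum_b\lambda_{y_b}$. The measure $\mu$ is supported in one atom of $P_{i-1}$, so
$$\mathbb E\operatorname{Var}_{u\sim\mu}W(u,\lambda_{y_1})\le\|W^\circ-W_{i-1}\|_2^2\le E_{j+1}-E_{i-1}+3r^{-1/2}.$$
Also $\mathbb E[1/w(\mu)]\le m_j$. By Markov's inequality and Lemma 6(c), outside an event of the stated probability we have
$$\operatorname{Var}_{u\sim\mu}W(u,\lambda_{y_1})\le\varepsilon^2\delta,\qquad\frac1{Kw(\mu)}\sum_b\Delta(y_b)\le\varepsilon\delta^2.\tag{4}$$

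Assume (4). The atoms $y_b$ have the same type. Thus the variance bound holds for all of them, and the numbers $W(\mu,\lambda_{y_b})$ lie in an interval $J$ of length $\varepsilon$. For each probability measure $\mu'\le\mu/\delta$, Cauchy–Schwarz gives
$$|W(\mu',\lambda_{y_b})-W(\mu,\lambda_{y_b})|\le\varepsilon.$$

Let $\nu'=g\nu$ be a probability measure with $g\le1/\delta$. Since $\mu'\le\lambda/(\delta w(\mu))$, the second bound in (4) gives
$$\Big|W(\mu',\nu')-\frac1K\sum_b\lambda_{y_b}(g)\,W(\mu',\lambda_{y_b})\Big|\le\varepsilon.$$
The coefficients $\lambda_{y_b}(g)/K$ sum to one. So $W(\mu',\nu')$ is within $2\varepsilon$ of $J$. ∎

### 4.4 Pairs from the same level

The logarithm in Theorem 1 comes from the near-orthogonality of rectangles of different shapes.

**Lemma 8.** *Let $R$ be a square-integrable function on a product of probability spaces, and let $t>0$. Call $R$ $(K,K')$-bad if there are $[0,1]$-valued $f,g$ with*
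$$|\langle f,Rg\rangle|>t\,(K'\|f\|_1+K\|g\|_1).$$
*The sum of $KK'$ over all $K,K'\in\{1,2,4,\dots\}$ for which $R$ is $(K,K')$-bad is $O(\|R\|_2^2/t^2)$.*

*Proof.* For integers $k,l\ge0$, let $\psi_{kl}$ be the supremum of $2^{(k+l)/2}|\langle f,Rg\rangle|$ over $[0,1]$-valued $f,g$ with $\|f\|_1\le2^{-k}$ and $\|g\|_1\le2^{-l}$.

Choose one such pair for each $(k,l)$, and put $h_{kl}=2^{(k+l)/2}f\otimes g$. Then
$$0\le\langle h_{kl},h_{k'l'}\rangle\le2^{-|k-k'|/2-|l-l'|/2}.$$
The Gram matrix has row sums at most $34$, so its operator norm is at most $34$. Taking suprema gives $\sum_{k,l}\psi_{kl}^2\le34\|R\|_2^2$.

If $f,g$ witness that $R$ is $(K,K')$-bad, choose $k,l$ with $2^{-k-1}<\|f\|_1\le2^{-k}$ and $2^{-l-1}<\|g\|_1\le2^{-l}$. Then
$$K'<2^{1+(k-l)/2}\psi_{kl}/t,\qquad K<2^{1+(l-k)/2}\psi_{kl}/t.$$
For fixed $k,l$, the sum of $KK'$ over powers of two satisfying these bounds is at most $16\psi_{kl}^2/t^2$. Sum over $k,l$. ∎

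**Lemma 9.** *Let $\mu,\nu\sim\mathcal S_j$ be independent, and let $D=E_{j+1}-E_{j-1}$. Then*
$$\mathbb P(\operatorname{osc}_\delta(\mu,\nu)>12\varepsilon)=O\!\left(\eta+\frac D{\varepsilon^2\delta^2\log^2(1/\delta)}\right).$$

*Proof.* For $x,y\in P_j$, let $R_{xy}$ be the kernel of $\Pi_{xy}W_{xy}\Pi_{yx}$ minus the constant value of $W_{j-1}$ on $x\times y$. The rectangles of the partitions $F_{xy}\times F_{yx}$ form a partition of $\Omega^2$ lying between $P_{j-1}\times P_{j-1}$ and $P_{j+1}\times P_{j+1}$. Hence $\mathbb E\|R_{xy}\|_2^2\le D$.

Let $\mu$ and $\nu$ be formed from $x_1,\dots,x_K$ and $y_1,\dots,y_{K'}$. Write $R_{ab}=R_{x_ay_b}$, and let $\operatorname{avg}$ denote the average over $a,b$. Given $K,K'$, each $(x_a,y_b)$ is a pair of independent random atoms. We claim that the following hold outside an event of the stated probability.

1. $\operatorname{avg}(\rho_{x_ay_b}+\rho_{y_bx_a})\le\varepsilon\delta^2$.
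2. $\operatorname{avg}\|R_{ab}\|_2\le\varepsilon\delta^{11/12}/2$.
3. $\operatorname{dep}(F_{x_ay_b},F_{x_ay_{b'}})\le\delta^2$ for all $a$ and all $b\ne b'$, and likewise with the two sides exchanged.
4. No $R_{ab}$ is $(K,K')$-bad, with $t=\varepsilon\delta$.

Condition 1 fails with probability $O(\eta)$, by Lemma 6(a) and the choice of $r$. Condition 2 fails with probability at most $4D/(\varepsilon^2\delta^{11/6})$.

For condition 3, the types of measure less than $\sqrt{\kappa_j}$ have total measure at most $T_j\sqrt{\kappa_j}$. On the other types, the law of $(y_b,y_{b'})$ is at most $\kappa_j^{-1/2}$ times the law of two independent atoms. By Lemma 6(b), each quantity in condition 3 therefore has expectation at most $3T_j\sqrt{\kappa_j}$. The failure probability is at most $6H^3T_j\sqrt{\kappa_j}/\delta^2\le\eta$.

By Lemma 8, condition 4 fails with probability at most
$$\frac1{|\mathcal K|^2}\sum_{K,K'\in\mathcal K}KK'\,\mathbb P\big(R_{xy}\text{ is }(K,K')\text{-bad}\big)=O\!\left(\frac D{\varepsilon^2\delta^2|\mathcal K|^2}\right).$$
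This proves the claim.

Assume conditions 1–4. Let $d$ be the constant value of $W_{j-1}$ on the support of $\mu\times\nu$. Take probability measures $\mu'=f\mu/\delta$ and $\nu'=g\nu/\delta$ with $0\le f,g\le1$. Thus
$$\sum_a\lambda_{x_a}(f)=K\delta,\qquad\sum_b\lambda_{y_b}(g)=K'\delta.$$
Put $f_{ab}=\Pi_{x_ay_b}f$ and $g_{ab}=\Pi_{y_bx_a}g$. By condition 1,
$$|W(\mu',\nu')-d|\le\varepsilon+\delta^{-2}\operatorname{avg}|\langle f_{ab},R_{ab}g_{ab}\rangle|.\tag{5}$$

Let $A_{ab}=\{f_{ab}>\delta^{1/3}\}$. Write $f_{ab}^+=f_{ab}1_{A_{ab}}$ and $f_{ab}^-=f_{ab}-f_{ab}^+$, and split $g_{ab}$ in the same way. Since $\|f_{ab}\|_1\le H\delta$,
$$\|f_{ab}\|_2^2\le H\delta,\qquad\|f_{ab}^-\|_2^2\le H\delta^{4/3},\qquad\lambda_{x_a}(A_{ab})\le H\delta^{2/3}.$$
The same bounds hold for $g$. By condition 2, replacing $f_{ab},g_{ab}$ by $f_{ab}^+,g_{ab}^+$ changes the right side of (5) by at most
$$2H\delta^{-5/6}\operatorname{avg}\|R_{ab}\|_2\le\varepsilon.$$

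The set $A_{ab}$ is a union of cells of $F_{x_ay_b}$. So condition 3 gives, for each $a$,
$$\begin{aligned}\sum_b\|f_{ab}^+\|_1=\sum_b\lambda_{x_a}(f1_{A_{ab}})&\le\lambda_{x_a}(f)+\sum_{b<b'}\lambda_{x_a}(A_{ab}\cap A_{ab'})\\&\le\lambda_{x_a}(f)+\tfrac12H^2(H^2\delta^{4/3}+\delta^2)\\&\le\lambda_{x_a}(f)+\delta.\end{aligned}$$
Hence $\sum_{a,b}\|f_{ab}^+\|_1\le2K\delta$, and similarly $\sum_{a,b}\|g_{ab}^+\|_1\le2K'\delta$. Condition 4 now gives
$$\sum_{a,b}|\langle f_{ab}^+,R_{ab}g_{ab}^+\rangle|\le4\varepsilon\delta^2KK'.$$
Altogether $|W(\mu',\nu')-d|\le6\varepsilon$. ∎

### 4.5 Mixing the levels

Let
$$L=\left\lceil\min\{\eta^{-1},\ \delta^{-1/2}/\log(1/\delta)\}\right\rceil.$$
By the pigeonhole principle, there is $m\le(L+1)\lceil1/(\varepsilon^2\delta\eta)\rceil=O(\Lambda)$ with
$$E_{m+L+1}-E_m\le\varepsilon^2\delta\eta.$$
Let $\mathcal S$ be the equal mixture of $\mathcal S_{m+1},\dots,\mathcal S_{m+L}$. By (3), it has size at most $\operatorname{twr}(O(\Lambda))$.

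We bound the probability that two independent measures from $\mathcal S$ fail to be $(12\varepsilon,\delta)$-uniform. Pairs from different levels contribute $O(\eta)$, by Lemma 7. Pairs from the same level contribute at most $1/L$. By Lemma 9, they also contribute at most
$$O\!\left(\eta+\frac1{L^2}\sum_{j=m+1}^{m+L}\frac{E_{j+1}-E_{j-1}}{\varepsilon^2\delta^2\log^2(1/\delta)}\right)=O\!\left(\eta+\frac\eta{L^2\delta\log^2(1/\delta)}\right).$$
By the choice of $L$, one of these two bounds is $O(\eta)$. This proves the upper bound in Theorem 1. ∎

## 5. The lower bound in Theorem 1

**Proposition 10.** *There are $s=\Omega(\Lambda)$ and a symmetric kernel $W$ on a finite probability space with rational masses such that $W$ has no $(\varepsilon,\delta,\eta)$-uniform system of size at most $\operatorname{twr}(s)$.*

We first deduce the lower bound. Apply the proposition with parameters $(3\varepsilon,2\delta,2\eta)$. Blow up the space to $n$ vertices, and choose edges independently with probabilities given by $W$. By Hoeffding's inequality and a union bound, some outcome has $|e(X,Y)-\sum_{X\times Y}W|=O(n^{3/2})$ for all vertex sets $X,Y$. Take $n$ large.

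Suppose this graph has an $(\varepsilon,\delta,\eta)$-regular equitable partition with at most $\operatorname{twr}(s)$ parts. A probability measure on a part $X$ with point masses at most $1/(2\delta|X|)$ is an average of uniform measures on subsets of size $\lceil\delta|X|\rceil$. So every regular pair is $(3\varepsilon,2\delta)$-uniform for the blown-up kernel. Weight the parts by size and project to the original space. This gives a $(3\varepsilon,2\delta,2\eta)$-uniform system, a contradiction.

The rest of this section proves Proposition 10.

### 5.1 A random kernel on a tree

This subsection has its own small parameters $\varepsilon,\delta,q$. Put
$$L=\left\lfloor\min\Big\{\frac1{2q},\ \frac1{\sqrt\delta\log(1/\delta)}\Big\}\right\rfloor,\qquad s=L\left\lfloor\frac{2^{-15}}{\varepsilon^2\delta q}\right\rfloor,\qquad p=qL,\qquad\theta=3\varepsilon.\tag{6}$$
Take a finite rooted tree with root at level $0$ and all leaves at level $s$. Identify each node with the set of leaves below it.

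A *bump* $b$ consists of a random set $R_b$ of ordered pairs of leaves and an independent uniform sign $\sigma_b$. The set is empty unless the bump is *active*. We use the following bumps, with all choices independent.

* **Global bumps.** There is one for each $t\in\{L,2L,\dots,s\}$. It is active with probability $q$. Each pair $(x,y)$ of level-$t$ nodes is selected with probability $16\delta$. If the bump is active, $R_b$ is the union of the selected rectangles $x\times y$.
* **Local bumps.** There is one for each $(x,y,\alpha,\beta)$, where $x,y$ are non-leaf nodes on the same level and $\alpha,\beta$ are powers of two in $[\delta,1]$. It is active with probability $p\delta^2/(\alpha\beta)$. Each child of $x$ is selected with probability $\alpha$, and each child of $y$ with probability $\beta$. If the bump is active, $R_b$ is the product of the two unions of selected children.

Let $W$ be $\frac12+\theta\sum_b\sigma_b1_{R_b}$, truncated to $[0,1]$. Its law is invariant under transposition and under tree automorphisms applied to either variable.

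Each bump is active with probability at most $1/2$. There are at most $4\log^2(1/\delta)$ pairs $(\alpha,\beta)$. So for every pair $(u,v)$ of leaves,
$$\sum_b\mathbb P((u,v)\in R_b)\le\frac{16sq\delta}L+4sp\delta^2\log^2(1/\delta)\le\frac{20sq\delta}L\le\frac1{128\theta^2}.\tag{7}$$

**Lemma 11.** *Let $\mu,\nu$ be independent, identically distributed random probability measures on the leaves, independent of $W$. Suppose they give every leaf mass less than $\delta$. Then*
$$\mathbb P(\operatorname{osc}_\delta(\mu,\nu)>\varepsilon)\ge2^{-17}q.$$

*Proof.* Call a rectangle $S\times T$ *large* if $\mu(S),\nu(T)\ge\delta$. Call a bump *exposed* if both $R_b$ and its complement contain a large rectangle.

*Step 1: if some bump is exposed, the oscillation exceeds $\varepsilon$ with conditional probability at least $1/4$.*

Fix $\mu,\nu$ and an ordering of the bumps. Condition on $b$ being the first exposed bump, and on $R_b$. Fix one large rectangle inside $R_b$ and one outside it.

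The signs remain independent and uniform. Each earlier bump is conditioned, independently of the others, on an event of probability at least $1/2$. By (7), the sum $\Sigma'=\sum_{b'\ne b}\sigma_{b'}1_{R_{b'}}$ therefore has second moment at most $1/(64\theta^2)$ at every point. Apply Markov's inequality twice. With probability at least $1/2$, we have $\theta|\Sigma'|\le1/4$ on at least half of the inside rectangle, measured by $\mu\times\nu$.

In that event, changing $\sigma_b$ from $-1$ to $1$ raises the density of the inside rectangle by at least $\theta$, because truncation is monotone. It leaves the outside rectangle unchanged. For one of the two signs, the two densities differ by at least $\theta/2>\varepsilon$.

It remains to show that some bump is exposed with probability at least $2^{-15}q$. We use the following consequence of Chebyshev's inequality.

> (∗) Suppose weights, each less than $\delta$, have sum $m$. Select each independently with probability $\alpha\le1/2$, where $\alpha m\ge8\delta$. With probability at least $1/2$, both the selected and the unselected weight are at least $\delta$.

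Indeed, the selected weight has variance at most $\alpha m\delta$. It therefore lies in $[\alpha m/2,3\alpha m/2]$ with probability at least $1/2$.

Call a node *heavy* for a measure if it has mass at least $\delta$, and *light* otherwise. Let $t(\mu)$ be the first level in $\{L,2L,\dots,s\}$ at which the light nodes have total mass at least $1/2$. Let $\mathcal C_t$ be the class of measures $\mu$ with $t(\mu)=t$ and no heavy node at level $t$.

*Step 2: $\mu$ and $\nu$ do not lie in a common class $\mathcal C_t$.*

Put $t=\min(t(\mu),t(\nu))$. After possibly exchanging the measures, $\mu$ has light mass at least $1/2$ at level $t$, and $\nu$ has a heavy node $y$ there. Apply (∗) to the pairs $(x,y)$ with $x$ light for $\mu$. The global bump at level $t$ is exposed with probability at least $q/2$.

*Step 3: $\mu,\nu\in\mathcal C_t$.*

For a node $x$ that is heavy for $\mu$, let $m_\mu(x)$ be the total mass of its light children. Call $x$ *usable* if $m_\mu(x)\ge16\delta$ or $\mu(x)\le1-\delta$. If $m_\mu(x)\ge16\delta$, choose a power of two $\alpha(x)$ with
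$$8\delta\le\alpha(x)m_\mu(x)<16\delta.$$
Otherwise put $\alpha(x)=1$. In both cases, $\alpha(x)\in[\delta,1]$ and $\delta/\alpha(x)\ge m_\mu(x)/16$.

Select the children of a usable node $x$ with probability $\alpha(x)$. With probability at least $1/2$, their union and its complement in the whole tree both have mass at least $\delta$. This is immediate if $\alpha(x)=1$, and follows from (∗) otherwise.

Define $\beta(y)$ in the same way for $\nu$. For usable $x,y$ on the same level, the local bump $(x,y,\alpha(x),\beta(y))$ is exposed with probability at least $2^{-10}p\,m_\mu(x)m_\nu(y)$.

Let $a_\mu(i)$ be the sum of $m_\mu(x)$ over usable nodes at level $i$. Then $\sum_ia_\mu(i)\le1$. Since the bumps are independent, some bump is exposed with probability at least
$$1-\exp(-2^{-10}p\langle a_\mu,a_\nu\rangle)\ge2^{-11}p\langle a_\mu,a_\nu\rangle.$$

The light mass of $\mu$ increases by more than $1/2$ between levels $t-L$ and $t$. This increase is the sum of $m_\mu(x)$ over heavy nodes at levels $t-L,\dots,t-1$. The unusable heavy nodes form a chain. The deepest contributes less than $16\delta$. The light children of all the others lie outside the deepest one, so they contribute less than $\delta$ in total. Thus $\sum_{i=t-L}^{t-1}a_\mu(i)\ge1/4$.

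Conditional on both lying in $\mathcal C_t$, the two measures are still independent and identically distributed. Under this conditioning,
$$\mathbb E\langle a_\mu,a_\nu\rangle=\|\mathbb Ea_\mu\|_2^2\ge\frac1{16L}.$$
Since $p=qL$, some bump is exposed with conditional probability at least $2^{-15}q$. ∎

### 5.2 The transfer lemma

Let $r\ge2$, and let $N_0\ge(rs/\eta)^C$ be a power of two, with $C$ a large constant. Put $N_t=2^{\lfloor N_{t-1}^{1/4}\rfloor}$. Then $N_t^{1/8}\ge2^{N_{t-1}^{1/8}}$, so $N_s^{1/8}\ge\operatorname{twr}(s)$.

Take a forest of $N_0$ trees of depth $s$, in which every node at level $t-1$ has $N_t/N_{t-1}$ children. Between each two distinct trees, place an independent copy of the random kernel of Section 5.1. Extend symmetrically, and put $W=0$ within each tree.

In this subsection, a *tuple* is an $r$-tuple of leaves from a single tree. Let $\Psi(U,V)$ be the indicator that the tuples $U,V$ lie in different trees and $\operatorname{osc}_\delta(\mu_U,\mu_V)>\varepsilon$. Let $\overline\Psi(U,V)$ be its expectation over $W$. A distribution on tuples is *spread* if each coordinate equals any given leaf with probability at most $64/N_s$.

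**Lemma 12.** *There is an outcome of $W$ such that, simultaneously for all spread distributions $\mathcal D$,*
$$\mathbb E\,\Psi(U,V)\ge\mathbb E\,\overline\Psi(U,V)-\eta,$$
*where $U,V$ are independent with law $\mathcal D$.*

*Proof.* Give each elementary random choice an *address*, which is a pair of nodes in different trees.

* The activity and sign of a global bump have the two roots as their address. Its selection of $(x,y)$ has address $\{x,y\}$.
* The activity and sign of a local bump at $(x,y)$ have address $\{x,y\}$. Its selection of a child $x'$ of $x$ has address $\{x',y\}$, and symmetrically for children of $y$.

The two levels in an address differ by at most one. Call the larger one the *stage* of the choice. The variable $\Psi(U,V)$ depends only on choices whose address consists of an ancestor of an entry of $U$ and an ancestor of an entry of $V$. (A node counts as its own ancestor.)

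Let $\Psi_t$ be the conditional expectation of $\Psi$ given all choices of stage at most $t$. Put $\Psi_{-1}=\overline\Psi$ and $Z_t=\Psi_t-\Psi_{t-1}$. Then $|Z_t|\le1$ and $\Psi-\overline\Psi=\sum_{t=0}^sZ_t$.

Fix $t$. The *description* of a tuple lists the level-$t$ ancestors of its entries and the level of the last common ancestor of each two entries. There are at most $N_t^r(s+1)^{r^2}$ descriptions. Two tuples with the same description are related by a tree automorphism that fixes levels $0,\dots,t$. Such an automorphism fixes the choices of stage at most $t$ and preserves the law of the later ones. Hence $Z_t(U,V)$ depends on $U,V$ only through their descriptions.

Put $t'=\max(t-1,0)$, $m=\lfloor N_{t'}^{1/3}\rfloor$ and $\gamma=\eta/(s+1)$. Call a list of tuples $U_1,\dots,U_m,V_1,\dots,V_m$ *separated* if no two of them share an ancestor at level $t'$.

For a separated list, the $m^2$ variables $Z_t(U_a,V_b)$ depend on disjoint sets of stage-$t$ choices. Given the earlier stages, they are independent and have mean zero. By Hoeffding's inequality, their average is less than $-\gamma/2$ with probability at most $\exp(-m^2\gamma^2/8)$.

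Take a union bound over lists of descriptions. Since $\log N_t\le N_{t'}^{1/4}$ and $C$ is large, the total probability is at most
$$\big(N_t^r(s+1)^{r^2}\big)^{2m}\exp(-m^2\gamma^2/8)<\frac1{s+1}.$$
We may therefore fix $W$ so that, for every $t$ and every separated list, the average is at least $-\gamma/2$.

Now let $\mathcal D$ be any spread distribution, and draw the $2m$ tuples independently from it. The list fails to be separated with probability at most $64(2mr)^2/N_{t'}\le\gamma/2$. Taking expectations gives $\mathbb EZ_t(U,V)\ge-\gamma$. Sum over $t$. ∎

### 5.3 Forcing parts into single trees

We return to the parameters of Proposition 10. To apply Lemma 12, we need many measures in the system to give substantial mass to a single tree. We enforce this with three auxiliary classes.

Let $\xi=\min(\varepsilon,\delta,\eta)$ and $h=\lfloor\xi^{-1/2}\rfloor$. The space $\Omega$ consists of four classes $A_0,A_1,A_2,A_3$, each of measure $1/4$, with the uniform measure within each class.

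The classes $A_0$ and $A_1$ are copies of $\{1,\dots,h\}$. For $i\in A_1$ and $j\in A_0$, put
$$W(i,j)=\frac i{2h}+\frac{1+\operatorname{sgn}(i-j)}4.$$

For every $m$, a greedy choice gives a binary code of length $m$, size $2^{\lfloor m/10\rfloor}$ and minimum distance at least $m/4$. Let $A_2$ be such a code with coordinates indexed by $A_1$. Take a second such code with coordinates indexed by $A_2$, and let $N_0$ be its size.

Let $A_3$ be the set of leaves of the forest of Section 5.2, with one tree for each word of the second code. Each leaf carries the word of its tree. For $j=2,3$, $u\in A_j$ and $v\in A_{j-1}$, let $W(u,v)$ be the $v$-th bit of the word of $u$.

Extend $W$ symmetrically. Its values on $A_3\times A_3$ will be chosen later. All remaining values are zero.

**Lemma 13.** *Whatever the values of $W$ on $A_3\times A_3$, a measure drawn from an $(\varepsilon,\delta,\eta)$-uniform system gives mass at least $1/16$ to some tree with probability at least $1/16$.*

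*Proof.* Define an *$A_j$-sample* $(\mu,u)$ by drawing $\mu$ from the system, drawing $u\sim\mu$, and conditioning on $u\in A_j$. Then $u$ is uniform in $A_j$, and the value $\mu$ has probability $4w(\mu)\mu(A_j)$. We use two consequences.

* If $\mu(B_\mu)\le\beta$ for every $\mu$, then $\mathbb P(u\in B_\mu)\le4\beta$.
* The measures in two independent samples form a non-uniform pair with probability at most $16\eta$.

For $j=1,2$, let $b_j$ be the probability that an $A_j$-sample has $\mu(\{u\})<\delta$. We first show that
$$b_1=O(\sqrt\xi+\delta+\eta).\tag{8}$$
If $\xi=\delta$, this follows from $b_1\le4h\delta$.

For the other cases, call a point $u$ of $A_0$ or $A_1$ *central* for $\mu$ if the sets $\{\le u\}$ and $\{\ge u\}$ within its class both have mass at least $\delta$. The noncentral points of a class have total mass less than $2\delta$. Call $\mu$ *wide* if it has at least two central points in $A_1$. Let $a$ be the probability that an $A_1$-sample has $\mu$ wide and $u$ central. Then $b_1\le12\delta+a$.

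Suppose $\xi=\varepsilon$. Increasing $i$ increases $W(i,j)$ by at least $1/(2h)>\varepsilon$. So a wide measure forms a non-uniform pair with every $\nu$ satisfying $\nu(A_0)\ge\delta$. An $A_0$-sample has this property with probability at least $1-4\delta\ge1/2$. Hence $a\le32\eta$.

Suppose $\xi=\eta$. Let $i\in A_1$ be central for a wide measure $\mu$, and suppose its copy in $A_0$ is central for $\nu$. Let $i'\in A_1$ be another central point for $\mu$. If $i'>i$, compare $\{\ge i'\}\times\{\le i\}$ with $\{\le i\}\times\{\ge i\}$. If $i'<i$, compare $\{\ge i\}\times\{\le i\}$ with $\{\le i'\}\times\{\ge i\}$. In both cases the densities differ by at least $1/4$, so $(\mu,\nu)$ is non-uniform.

In an $A_0$-sample $(\nu,v)$, the point $v$ is noncentral with probability at most $8\delta$. So all but $16\delta h$ values of $v$ are central with conditional probability at least $1/2$. Therefore $(a-16\delta)/(2h)\le16\eta$. This completes the proof of (8).

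Next let $j\in\{2,3\}$. Take an $A_j$-sample $(\mu,u)$, and draw another point $u'$ independently from $\mu$ conditioned on $A_j$. Let $c_j$ be the probability that $u$ and $u'$ have different words. For an independent $A_{j-1}$-sample $(\nu,v)$, the two words differ at $v$ with probability at least $c_j/4$.

If $(\mu,\nu)$ is uniform and $\nu(\{v\})\ge\delta$, then one of the two subsets of $A_j$ defined by the $v$-th bit has $\mu$-mass less than $\delta$. Given such $\mu,\nu,v$, the two bits differ with probability at most $2\delta/\mu(A_j)$. This last quantity has expectation at most $8\delta$. Hence
$$c_j\le4(b_{j-1}+16\eta+8\delta).$$

Suppose the points with the same word as $u$ have total $\mu$-mass less than $\beta$. Then either $\mu(A_j)<2\beta$, or $u'$ has a different word with conditional probability at least $1/2$. So this event has probability at most $8\beta+2c_j$.

Taking $j=2$ and $\beta=\delta$ gives $b_2\le8\delta+2c_2$. By (8), it follows that $c_3=O(\sqrt\xi+\delta+\eta)\le1/8$.

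Now take $j=3$ and $\beta=1/16$. With probability at least $1/4$, the measure in an $A_3$-sample gives mass at least $1/16$ to some tree. Such measures have probability at least $1/16$ in the system itself. ∎

### 5.4 Proof of Proposition 10

Use Sections 5.1 and 5.2 with $(\varepsilon,\delta,q)$ replaced by $(2\varepsilon,32\delta,2^{30}\eta)$. By (6), $s=\Theta(\Lambda)$. Let $r$ be the sample size of Lemma 4 for $(\varepsilon,16\delta,\eta)$.

We have $rs/\eta\le\exp(\xi^{-O(1)})$, while $N_0$ is doubly exponential in $\Omega(\xi^{-1/2})$. So $N_0$ is large enough for Lemma 12. On $A_3\times A_3$, let $W$ be the kernel supplied by that lemma.

Suppose $W$ has an $(\varepsilon,\delta,\eta)$-uniform system of size $M\le\operatorname{twr}(s)$. Condition the system on the event in Lemma 13. For each remaining $\mu$, choose a tree of mass at least $1/16$, and let $\mu^*$ be $\mu$ conditioned on that tree. Then $\mu^*\le16\mu$ and $\mathbb E\mu^*\le256\lambda$.

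Let $\mathcal D$ be the law of the tuple obtained by drawing $\mu^*$ and then $r$ independent points from it. Each leaf has $\lambda$-mass $1/(4N_s)$, so $\mathcal D$ is spread.

Two independent measures $\mu^*,\nu^*$ are $(\varepsilon,16\delta)$-uniform except with probability at most $256\eta$. By Lemma 4, for independent $U,V\sim\mathcal D$,
$$\mathbb E\,\Psi(U,V)\le257\eta.\tag{9}$$

On the other hand, let $w^*(\mu)$ denote the conditioned probabilities. Then $w^*(\mu)\mu^*(\{u\})\le64/N_s$ for every leaf $u$. So two specified entries of $U$ coincide with probability
$$\sum_\mu w^*(\mu)\sum_u\mu^*(\{u\})^2\le\frac{64M}{N_s}.$$
Since $M\le N_s^{1/8}$, all entries of $U$ are distinct with probability at least $1/2$. In that case $\mu_U$ gives each leaf mass at most $1/r<32\delta$.

Identify all the trees with one fixed tree. Conditional on each of $U,V$ having distinct entries, $\mu_U$ and $\mu_V$ are independent and identically distributed. Lemma 11 applies to them and a fresh copy of the random kernel. When $U,V$ lie in different trees, $\overline\Psi(U,V)$ is exactly the probability that this fresh copy makes their pair non-uniform. They lie in the same tree with probability at most $64/N_0\le\eta$. Hence
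$$\mathbb E\,\overline\Psi(U,V)\ge\tfrac14\cdot2^{-17}\cdot2^{30}\eta-\eta=2047\eta.$$
Lemma 12 now gives $\mathbb E\,\Psi(U,V)\ge2046\eta$, contradicting (9). This proves Proposition 10 and completes the proof of Theorem 1. ∎

## References

1. D. Conlon and J. Fox, *Bounds for graph regularity and removal lemmas*, Geom. Funct. Anal. 22 (2012), 1191–1256.
2. J. Fox and L. M. Lovász, *A tight lower bound for Szemerédi's regularity lemma*, Combinatorica 37 (2017), 911–951.
3. A. Frieze and R. Kannan, *Quick approximation to matrices and applications*, Combinatorica 19 (1999), 175–220.
4. F. Garbe and J. Hladký, *A tower lower bound for the degree relaxation of the Regularity Lemma*, arXiv:2410.05023.
5. W. T. Gowers, *Lower bounds of tower type for Szemerédi's uniformity lemma*, Geom. Funct. Anal. 7 (1997), 322–337.
6. B. Green, *A Szemerédi-type regularity lemma in abelian groups, with applications*, Geom. Funct. Anal. 15 (2005), 340–376.
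7. K. Hosseini, S. Lovett, G. Moshkovitz and A. Shapira, *An improved lower bound for arithmetic regularity*, Math. Proc. Cambridge Philos. Soc. 161 (2016), 193–197; arXiv:1405.4409.
8. Y. Ishigami, *A simple regularization of hypergraphs*, arXiv:math/0612838.
9. L. Lovász and B. Szegedy, *Szemerédi's lemma for the analyst*, Geom. Funct. Anal. 17 (2007), 252–270.
10. G. Moshkovitz and A. Shapira, *A short proof of Gowers' lower bound for the regularity lemma*, Combinatorica 36 (2016), 187–194.
11. E. Szemerédi, *Regular partitions of graphs*, Colloq. Internat. CNRS 260, CNRS, Paris, 1978, 399–401.
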